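\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Controllability of the ``good'' Boussinesq equation]{Large-data boundary controllability in arbitrarily short time for the ``good'' Boussinesq equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ``good'' Boussinesq equation on a bounded interval, with the value and the slope of the solution prescribed at both ends. We prove that the boundary data can take any state in $H^s\times H^{s-2}$, $s\ge0$, exactly to any other such state, in any positive time. No smallness is assumed and no interior force is used. In particular, blow-up can always be prevented from the boundary. The earlier controllability results for this equation concern small data. The proof uses a transformation of Miura type whose range contains every smooth state, and shows that a high-frequency wave train crossing the interval translates the underlying solution.
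\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the ``good'' Boussinesq equation with nonhomogeneous boundary conditions:
\begin{equation}\label{eq:B}
\begin{cases}
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0,\quad x\in(0,L),\ t\in(0,T),\\
u(0,t)=h_1(t),\qquad u_x(0,t)=h_2(t),\\
u(L,t)=h_3(t),\qquad u_x(L,t)=h_4(t),\\
u(x,0)=f(x),\qquad u_t(x,0)=g(x).
\end{cases}
\end{equation}
The solution is real-valued. We call $(u,u_t)$ its state and measure it in $\HH^s=H^s(0,L)\times H^{s-2}(0,L)$.

The equation models a nonlinear string and has a Lax pair \cite{Z}. On the line, local well-posedness was obtained by Bona and Sachs \cite{BS} for regular data, by Linares \cite{L} in $L^2$, and by Kishimoto \cite{K} at the sharp exponent $s=-\frac12$. On the half-line, with $u$ and $u_x$ prescribed at the origin, Himonas and Mantzavinos \cite{HM} treated $s>\frac12$. Compaan and Tzirakis \cite{CT} reached $s>-\frac14$ and proved nonlinear smoothing. See \cite{LiRZ,AM} for other boundary value problems. The existence time in these results shrinks as the data grow. This cannot be avoided, since solutions blow up \cite{KL}. An explicit example is
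\begin{equation}\label{eq:blow}
u=\tfrac12+6\,\p_x^2\log\bigl((x-x_0)^2+2\sqrt3\,(t_0-t)\bigr).
\end{equation}

The local theory thus leaves two basic questions open. Which states can the boundary data produce? Can they stop a singularity that is about to form in the interior? For semilinear wave and heat equations with a focusing power nonlinearity, the answer to the second question is in general no \cite{Zu,FZ}. We answer both questions for \eqref{eq:B}. We first fix the terminology.

\begin{definition}\label{def}
Let $s\ge0$. An $H^s$ solution on $[0,T]$ is a distributional solution of the equation in \eqref{eq:B} such that, on $[0,L]\times[0,T]$,
\[
u\in C^0_tH^s_x\cap C^1_tH^{s-2}_x\cap L^4_tL^\infty_x\cap C^0_xH^{1/4}_t,\qquad u_x\in C^0_xH^{-1/4}_t.
\]
Its boundary data are the values of $u$ and $u_x$ at $x=0$ and $x=L$.
\end{definition}

\begin{theorem}\label{main}
Let $L,T>0$ and $s\ge0$, and let $(f,g)$ and $(f_T,g_T)$ be arbitrary elements of $\HH^s$. There are boundary data $h_1,h_3\in H^{1/4}(0,T)$ and $h_2,h_4\in H^{-1/4}(0,T)$ for which \eqref{eq:B} has a unique $H^s$ solution on $[0,T]$, and this solution satisfies
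\[
u(\cdot,T)=f_T,\qquad u_t(\cdot,T)=g_T.
\]
For any prescribed integer $n$, one can arrange that $u\in C^n([0,L]\times(0,T))$.
\end{theorem}

In particular, every initial state admits boundary data for which the solution is global and vanishes for $t\ge T$. This includes the state of \eqref{eq:blow} at a time arbitrarily close to $t_0$, however far $x_0$ is from the ends. The theorem also applies to the forced equation
\begin{equation}\label{eq:F}
u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=F.
\end{equation}

\begin{corollary}\label{cor}
Let $T>0$ and $s\ge3$, and let $\omega$ be a nonempty open interval.
\begin{enumerate}
\item On a circle, any two states in $H^s\times H^{s-2}$ are joined in time $T$ by a solution of \eqref{eq:F} with $F\in C^0_tH^{s-3}_x$ supported in $\omega$.
\item The same holds on the half-line, with suitable boundary data at $x=0$, for any two states supported to the left of $\omega$.
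\end{enumerate}
\end{corollary}

Action at a single end is not enough in general. Proposition \ref{oneend} shows that the conclusion of Theorem \ref{main} fails on the half-line, and on an interval whose other end is free. We do not decide the case in which the other end is clamped. Nor do we decide whether $h_1,h_2$ alone can always prevent blow-up on the half-line.

The idea of the proof is to push the initial state out of the interval before it has time to evolve. We first show that every smooth state is the image, under an explicit differential substitution, of a state of the equation
\begin{equation}\label{eq:z}
\E(z):=z_t-iz_{xx}+\tfrac12\bar z_x^{\,2}-e^{-\Im z}=0.
\end{equation}
We then superpose on a solution of \eqref{eq:z} a wave train of wave number $N\gg1$ and amplitude $N^{-1/2}\alpha(t)$. In the original variable its amplitude is of order $N^{3/2}$. Its averaged effect is to add the transport term $\frac12\alpha^2z_x$ to \eqref{eq:z}.

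To justify this we must solve a linearized equation with a coefficient of size $\sqrt N$ in front of $\bar y_x$. The conjugation couples each propagating time frequency to an evanescent one, which yields a gain of exactly $N^{-1/2}$. The estimate therefore closes only for small $\alpha$. However, the required smallness does not depend on the underlying solution. We can thus stack many wave trains, with widely separated frequencies, and obtain any translation we wish.

As far as we know, all earlier controllability theorems for this equation are local. Small states were treated by Zhang \cite{Zh} and by Cerpa and Rivas \cite{CR} on the circle, and by Cr\'epeau \cite{Cr} and by Ben Amara and Bouzidi \cite{BB} on an interval. Laurent, Rivas and Rosier \cite{LRR} treated small analytic states. Whether the control time can be independent of the size of the data was asked for the KdV equation in \cite{LRZ} and in \cite[Open Problem 5.3]{CRZ}. For nonlinear Schr\"odinger equations, small-time global results have appeared very recently; see \cite{N} for bilinear controls, and \cite{NLS} and its references for localized and boundary controls.

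Flushing a domain by a large drift belongs to Coron's return method \cite{Co}. For KdV, Chapouly \cite{Ch} produced the drift with an additional interior control, and Gagnon \cite{G} used solitons to carry fluid particles out of the domain. The drift found here resembles the slipping of a vortex filament that carries a fine helix \cite{JS}. Without its exponential term, \eqref{eq:z} is a potential form of the modified Boussinesq system of Fordy and Gibbons \cite{FG}. Related systems with exponential terms occur in the classification \cite{MSY}, and we claim no novelty for the equation itself.

The paper is arranged as follows. Section \ref{notation} fixes the notation, and Section \ref{reform} gives two reformulations of the equation. Section \ref{estimates} states the linear and nonlinear estimates. Section \ref{global} constructs the solution in Theorem \ref{main}, and Section \ref{uniq} proves its uniqueness. The estimates are proved in Section \ref{proofs}. The algebra of the substitution is in the Appendix.

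\section{Notation \& Function Spaces}\label{notation}

Sobolev spaces on intervals are defined by restriction. Throughout, $I$ is a compact interval of length at most $\ell$, and implicit constants may depend on $\ell$. For functions on $I\times\R$ we use the Fourier transform in time,
\[
\widehat G(x,\tau)=\int_\R e^{i\tau t}G(x,t)\,dt,
\]
and the spaces
\[
\X^k=L^2_x\bigl(I;H^k_t(\R)\bigr),\qquad \Y^k=L^\infty_x\bigl(I;H^k_t(\R)\bigr),\qquad k=0,1,2,\dots
\]
We regard them as real Banach spaces. Note that $\Y^k\subset\X^k$, and that $\Y^k$ is an algebra for $k\ge1$.

Given $\gamma\ge1$, let $\kappa(\tau)$ be the square root of $\tau+i\gamma$ in the first quadrant. Set
\[
\mu(\tau)=\bigl(\ell^{-1}+\Im\kappa(\tau)\bigr)^{1/2},\qquad \|G\|_\pm=\|\mu^{\pm1}\widehat G\|_{L^2(I\times\R)}.
\]
Since $\mu\ge\ell^{-1/2}$, we have, uniformly in $\gamma$,
\begin{equation}\label{eq:emb}
\|G\|_-\lesssim\|G\|_{L^2}\lesssim\|G\|_+.
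\end{equation}
Coefficients are measured by
\begin{equation}\label{eq:br}
[b]=\int_\R\langle\sigma\rangle^{1/4}\sup_{x\in I}|\widehat b(x,\sigma)|\,d\sigma\ \lesssim\ \sup_{x\in I}\int_\R\bigl(|b|+|b_{tt}|\bigr)\,dt,
\end{equation}
where $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$. Multiplying $b$ by $e^{iNx}$ does not change $[b]$.

An operator is \emph{causal} if, for every $t_0$, it preserves the property of vanishing for $t<t_0$. A function is \emph{flat} at $t=0$ if all its derivatives vanish there. A family $r^N$ is \emph{negligible} if $\|r^N\|_{C^k}=O(N^{-M})$ as $N\to\infty$, for all $k$ and $M$. We use Borel's lemma freely. We also use that smooth functions on a rectangle have a linear extension operator which is bounded in every $C^k$.

\section{Reformulations and Auxiliary Results}\label{reform}

The substitution $U=u-\frac12$ turns the equation into
\begin{equation}\label{eq:U}
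U_{tt}+U_{xxxx}+(U^2)_{xx}=0.
\end{equation}
Definition \ref{def} carries over to $U$. Solutions may be reversed in time. They may also be concatenated when their states match, since characteristic functions of intervals are multipliers on $H^{\pm1/4}$.

The first reformulation is standard. If
\begin{equation}\label{eq:Psi}
\Psi_t=i\Psi_{xx}-(\Im\Psi)^2,
\end{equation}
then $U=\Im\Psi$ solves \eqref{eq:U}, and its state is $(\Im\Psi,\Re\Psi_{xx})$. Integrating the second component twice, we see that every state in $\HH^s$ has this form, with $\|\Psi\|_{H^s(0,L)}$ bounded by a multiple of its norm. We use \eqref{eq:Psi} for the next two lemmas, which are proved in Sections \ref{smooth_prf} and \ref{small_prf}.

\begin{lemma}\label{smooth}
Let $s\ge0$. Every element of $\HH^s$ is the initial state of an $H^s$ solution of \eqref{eq:U} on some interval $[0,\delta]$ which is smooth on $[0,L]\times(0,\delta]$.
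\end{lemma}

\begin{lemma}\label{small}
Let $m\ge3$ be an integer and let $T>0$. There is $\eta_0>0$ such that every state of $\HH^m$ norm less than $\eta_0$ is joined to $(0,0)$ by an $H^m$ solution of \eqref{eq:U} on $[0,T]$.
\end{lemma}

For large states we use \eqref{eq:z}. Given a complex function $z$, put $p=\Im z_x$, $q=\Re z_x$, $E=e^{-\Im z}$, and define
\begin{equation}\label{eq:miura}
\begin{split}
\UU[z]&=\tfrac12E-2p_x-\tfrac12(p^2+q^2),\\
\VV[z]&=-2q_{xx}-p_xq-3pq_x-p^2q+\tfrac13q^3-\tfrac12Eq.
\end{split}
\end{equation}
Write $\mathcal S(z)=(\UU[z],\p_x\VV[z])$. The map $\mathcal S$ is continuous from $C^{m+2}([0,L])$ to $\HH^m$ for $m\ge2$. The following lemma is proved in the Appendix.

\begin{lemma}\label{miura}\
\begin{enumerate}
\item If $z$ is a smooth solution of \eqref{eq:z}, then $\UU[z]$ solves \eqref{eq:U}, and its state at time $t$ is $\mathcal S(z(\cdot,t))$.
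\item Every pair of real functions in $C^\infty([0,L])$ equals $\mathcal S(z)$ for some $z\in C^\infty([0,L])$.
\end{enumerate}
\end{lemma}

\section{A Priori Estimates}\label{estimates}

No boundary conditions are imposed in this section. The boundary data will be read off from the solution once it has been constructed.

\subsection{Linear Estimates}
Define the operator $R$ by
\begin{equation}\label{eq:R}
\widehat{RG}(x,\tau)=\frac1{2\kappa(\tau)}\int_Ie^{i\kappa(\tau)|x-x'|}\,\widehat G(x',\tau)\,dx'.
\end{equation}
The first lemma is a form of Kato smoothing. It is proved in Section \ref{res_prf}.

\begin{lemma}\label{res}
The operator $R$ is causal and commutes with time translations, and $(\p_t-i\p_x^2)(e^{\gamma t}RG)=e^{\gamma t}G$ on $I\times\R$. Uniformly in $\gamma\ge1$,
\begin{align}
\|RG\|_{\Y^k}+\|\p_xRG\|_{\Y^k}&\lesssim\|G\|_{\X^k},\label{eq:R1}\\
\sqrt\gamma\,\|RG\|_++\|\p_xRG\|_+&\lesssim\|G\|_-.\label{eq:R2}
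\end{align}
\end{lemma}

The next estimate, proved in Section \ref{conj_prf}, gives the gain due to conjugation.

\begin{lemma}\label{conj}
Uniformly in $\gamma\ge1$ and $\Omega\ge0$,
\[
\bigl\|\overline{b\,e^{-i\Omega t}\,Y}\bigr\|_-\lesssim(\gamma+\Omega)^{-1/4}\,[b]\,\|Y\|_+.
\]
\end{lemma}

Now consider the equation
\begin{equation}\label{eq:lin}
y_t-iy_{xx}+\overline{w\,y_x}+c\,y_x+d\,\Im y=F.
\end{equation}
For $y=e^{\gamma t}RG$ it becomes $(1+K)G=e^{-\gamma t}F$, where
\[
KG=\overline{w\,\p_xRG}+c\,\p_xRG+d\,\Im RG.
\]

\begin{lemma}\label{lin}
There is $c_0>0$, depending only on $\ell$, with the following property. Let $N\ge1$. Let $w,c,d$ be smooth functions on $I\times\R$ whose $j$-th time derivatives are bounded by $M_jN^{2j+1}$, $j\ge0$. Suppose that
\begin{equation}\label{eq:w}
w=w_0+\sqrt N\,w_1e^{-iN^2t}+w_2,\qquad [w_1]\le c_0,\quad\|w_2\|_{L^\infty}\le c_0,
\end{equation}
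and that $\|c\|_{L^\infty}\le c_0$ and $[w_0]+\|d\|_{L^\infty}\le M$. Then, for some $\gamma=\gamma(\ell,M)$, the operator $1+K$ has a causal inverse on every $\X^k$, and
\[
\|(1+K)^{-1}\|_{\X^k\to\X^k}\le C(k,\ell,M_0,\dots,M_k)\,N^{4k+1}.
\]
If $F\in C_c^\infty(I\times\R)$ vanishes for $t<t_0$, then \eqref{eq:lin} has a smooth solution which vanishes for $t<t_0$.
\end{lemma}

The proof is in Section \ref{lin_prf}. It is essential that $c_0$ does not depend on $M$.

\subsection{Nonlinear Estimates}
We call a family $Z^N\in C^\infty(I\times\R)$ \emph{admissible} if two conditions hold for large $N$. First, $|\p_x^i\p_t^jZ^N|\le C_{ij}N^{i+2j}$ for all $i,j\ge0$. Second, $w=\p_xZ^N$ has a decomposition \eqref{eq:w} in which $w_0$ is independent of $N$ and $[w_0]<\infty$. Small errors can be removed from such families, as we show in Section \ref{corr_prf}.

\begin{lemma}\label{corr}
Let $Z^N$ be admissible. Let $r^N\in C^\infty(I\times[0,T])$ be negligible and flat at $t=0$, and fix an integer $m\ge0$. For large $N$ there is $y^N\in C^\infty(I\times[0,T])$ such that
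\[
\E(Z^N+y^N)=\E(Z^N)-r^N,\qquad y^N(\cdot,0)=0,
\]
and $\|y^N\|_{C^m}\to0$ as $N\to\infty$.
\end{lemma}

The last lemma constructs the wave train. It is proved in Section \ref{wkb_prf}.

\begin{lemma}\label{wkb}
Let $I=[x_0,x_1]$, let $\alpha\in C_c^\infty((0,T))$ be real, and put
\begin{equation}\label{eq:A0}
A_0(x,t)=\alpha(t)\,e^{-i\alpha(t)^2(x-x_0)/12}.
\end{equation}
Assume that
\begin{equation}\label{eq:alpha}
[A_0]\le c_0/2,\qquad\|\alpha\|_{L^\infty}^2\le c_0.
\end{equation}
Let $P_0\in C^\infty(I\times[0,T])$ be any solution of
\begin{equation}\label{eq:drift}
\E(P_0)+\tfrac12\alpha^2\p_xP_0=0.
\end{equation}
Then there is an admissible family $Z^N$ such that $\E(Z^N)$ is negligible on $I\times[0,T]$, $Z^N=P_0$ for small $t\ge0$, and $Z^N(\cdot,T)\to P_0(\cdot,T)$ in $C^\infty(I)$.
\end{lemma}

\section{Global Theory: Proof of Theorem \ref{main}}\label{global}

We first show that a solution can be translated by an arbitrary distance.

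\begin{proposition}\label{shift}
Let $D,\delta,\eta>0$ and let $m\ge0$ be an integer. Let $z$ be a smooth solution of \eqref{eq:z} on $[-D,L]\times[0,\delta]$. There is a smooth solution $\tilde z$ of \eqref{eq:z} on $[0,L]\times[0,\delta]$ such that $\tilde z(\cdot,0)=z(\cdot,0)$ on $[0,L]$ and
\[
\|\tilde z(\cdot,\delta)-z(\cdot-D,\delta)\|_{C^m([0,L])}<\eta.
\]
\end{proposition}

\begin{proof}
Take $\ell=L+D$. Fix a real $\alpha_0\in C_c^\infty((0,\delta))$ with $\frac12\int\alpha_0^2=D$. For an integer $J$ put
\[
\alpha=J^{-1/2}\alpha_0,\qquad\beta(t)=\frac12\int_0^t\alpha^2,\qquad I_j=[-D+jD/J,\,L].
\]
By \eqref{eq:br}, the function \eqref{eq:A0} satisfies $[A_0]\le C(\alpha_0,\ell)J^{-1/2}$ on any interval of length at most $\ell$. Fix $J$ so large that \eqref{eq:alpha} holds on all such intervals.

Let $z_0=z$. Suppose that $1\le j\le J$ and that $z_{j-1}$ is a smooth solution on $I_{j-1}\times[0,\delta]$. Since $0\le\beta\le\beta(\delta)=D/J$, the function
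\[
P_0(x,t)=z_{j-1}(x-\beta(t),t)
\]
is defined on $I_j\times[0,\delta]$, and it solves \eqref{eq:drift}. Apply Lemma \ref{wkb}, and then Lemma \ref{corr} with $r^N=\E(Z^N)$. For $N$ large, depending on $z_{j-1}$, we obtain a smooth solution $z_j=Z^N+y^N$ of \eqref{eq:z} on $I_j\times[0,\delta]$. It satisfies $z_j(\cdot,0)=z_{j-1}(\cdot,0)$ and
\[
\|z_j(\cdot,\delta)-z_{j-1}(\cdot-D/J,\delta)\|_{C^m(I_j)}<\eta/J.
\]
Condition \eqref{eq:alpha} does not involve $z_{j-1}$, so the same $\alpha$ serves at every step. The function $\tilde z=z_J$ has the required properties.
\end{proof}

We now prove the existence part of Theorem \ref{main}. It suffices to join an arbitrary state of \eqref{eq:U} to $(0,0)$ in time at most $T/2$. Indeed, $U=0$ is stationary, and the target is reached from it by time reversal. Fix an integer $m\ge\max\{s,3,2n+1\}$, and let $\eta_0$ be given by Lemma \ref{small} for the time $T/6$.

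By Lemma \ref{smooth}, we reach a smooth state in time at most $T/6$. By Lemma \ref{miura}, this state equals $\mathcal S(z_{\rm in})$, and $(0,0)=\mathcal S(z_{\rm out})$, for some $z_{\rm in},z_{\rm out}\in C^\infty([0,L])$. Put $D=L+1$ and choose $z_*\in C^\infty([-D,L])$ with
\[
z_*(x)=z_{\rm in}(x),\qquad z_*(x-D)=z_{\rm out}(x)\qquad(0\le x\le L).
\]

Next we solve \eqref{eq:z} for a short time with initial value $z_*$. The equation determines all time derivatives at $t=0$ recursively. By Borel's lemma there is $Z\in C_c^\infty([-D,L]\times\R)$ such that $Z(\cdot,0)=z_*$ and $\E(Z)$ is flat at $t=0$. The constant family $Z^N=Z$ is admissible. If $\zeta_0\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$, then $r^N=\zeta_0(Nt)\E(Z)$ is negligible. Lemma \ref{corr}, with one large $N$, gives a smooth solution $z$ on $[-D,L]\times[0,1/N]$ with $z(\cdot,0)=z_*$.

As $\delta\to0$, we have $z(\cdot-D,\delta)\to z_{\rm out}$ in $C^{m+2}([0,L])$. Choose $\delta\le T/6$ small, and then apply Proposition \ref{shift} in $C^{m+2}$ with $\eta$ small. By the continuity of $\mathcal S$, we obtain a solution $\tilde z$ with
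\[
\tilde z(\cdot,0)=z_{\rm in},\qquad\|\mathcal S(\tilde z(\cdot,\delta))\|_{\HH^m}<\eta_0.
\]
Thus $\UU[\tilde z]$ is a smooth solution of \eqref{eq:U} which takes our state into the ball of Lemma \ref{small}. That lemma brings it to $(0,0)$ in a further time $T/6$.

The complete solution lies in $C^0_tH^m_x\cap C^1_tH^{m-2}_x$ on compact subintervals of $(0,T)$. By the equation, $\p_t^ju\in C^0_tH^{m-2j}_x$ there for $2j<m$. Hence $u\in C^n([0,L]\times(0,T))$. Uniqueness is proved in Section \ref{uniq}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
On the circle $\T$, let $I$ be the complement of an open arc compactly contained in $\omega$. Let $\chi$ be smooth, supported in the interior of $I$, and equal to $1$ near $\T\setminus\omega$. Theorem \ref{main} gives a solution $v$ on $I$ joining the restrictions of the two states. Patching two solutions of $\tilde v_{tt}+\tilde v_{xxxx}=0$ with a cut-off in time, we obtain $\tilde v\in C^0_tH^s_x\cap C^1_tH^{s-2}_x$ on $\T$ which has the given end states and satisfies $\tilde v_{tt}+\tilde v_{xxxx}\in C^0_tH^{s-2}_x$. Put $u=\chi v+(1-\chi)\tilde v$ and define $F$ by \eqref{eq:F}. Then $F$ is supported in $\omega$. It lies in $C^0_tH^{s-3}_x$ because $[\p_x^4,\chi]$ has order three.

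On the half-line we may assume that $\omega=(L',L)$. Take $v$ from Theorem \ref{main} on $[0,L]$ and put $u=\chi v$, where $\chi=1$ near $[0,L']$ and $\chi=0$ near $[L,\infty)$.
\end{proof}

We end this section with the obstruction to control from one end. Write $\mathcal M=u_{xx}+u^2-u$, so that the equation reads $u_{tt}+\mathcal M_{xx}=0$. The end $x=L$ is called free if $\mathcal M=\mathcal M_x=0$ there.

\begin{proposition}\label{oneend}
Let $L,T>0$. There is $g\in C_c^\infty((0,L))$ such that no $C^4$ solution on $[0,L]\times[0,T]$ with a free end at $x=L$ and initial state $(0,g)$ satisfies $u(\cdot,T)=0$. The same is true of solutions on the half-line in $C^0_tL^2_x\cap C^1_tH^{-2}_x$.
\end{proposition}

\begin{proof}
Take $g=-\Lambda\varphi''$, where $0\le\varphi\in C_c^\infty((0,L))$ and $\varphi\not\equiv0$. If $u(\cdot,T)=0$, then
\[
T\Lambda\varphi+\int_0^T(T-t)\mathcal M\,dt
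\]
is affine in $x$. It therefore vanishes, either by the condition at $x=L$ or because it belongs to $H^{-2}(\R^+)$. Completing the square gives
\[
\int\mathcal M\varphi^4\,dx\ge-\frac14\int\bigl(12\varphi'^2+4\varphi\varphi''-\varphi^2\bigr)^2dx=:-C_\varphi.
\]
Hence $\Lambda\int\varphi^5\le C_\varphi T/2$, which fails for large $\Lambda$.
\end{proof}

\section{Uniqueness of Solutions}\label{uniq}

Let $u$ and $\tilde u$ be $H^0$ solutions with the same initial and boundary data. Put $y=u-\tilde u$ and $F=(1-u-\tilde u)y\in L^4_tL^2_x$, and set
\[
Y(t)=\int_0^t(t-t')y(t')\,dt',\qquad\mathcal F(t)=\int_0^t(t-t')F(t')\,dt'.
\]
Then $Y_{tt}+Y_{xxxx}=\mathcal F_{xx}$, so $Y\in C^0_tH^2_x$. The functions $Y$ and $Y_x$ are the pairings in time of $y$ and $y_x$ with $(t-\cdot)_+\in H^{1/4}(0,T)$. They therefore vanish at both ends, and $Y(t)\in H^2_0(0,L)$.

Let $e_j\in H^2_0(0,L)$ be an orthonormal basis of $L^2$ with $e_j''''=\omega_j^2e_j$ and $\omega_j>0$. Pair the equation for $Y$ with $e_j$, solve the resulting ordinary differential equation, and differentiate twice. This gives
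\[
\langle y(t),e_j\rangle=\int_0^t\sin\bigl(\omega_j(t-t')\bigr)\,\langle F(t'),e_j''/\omega_j\rangle\,dt'.
\]
The functions $e_j''/\omega_j$ are orthonormal. By the inequalities of Minkowski and Bessel,
\[
\|y(t)\|_{L^2}\le\int_0^t\bigl(1+\|u\|_{L^\infty_x}+\|\tilde u\|_{L^\infty_x}\bigr)\|y\|_{L^2_x}\,dt'.
\]
Gronwall's inequality gives $y=0$.

\section{Proofs of Estimates}\label{proofs}

\subsection{Proof of Lemma \ref{smooth}: Smoothing of Rough States}\label{smooth_prf}

We use the following standard bounds for $S(t)=e^{it\p_x^2}$ on time intervals of length at most one; see \cite{KPV,ET}. The first contains the Strichartz and Kato inequalities:
\begin{equation}\label{eq:str}
\|S(t)\phi\|_{L^4_tL^\infty_x}+\|S(t)\phi\|_{C^0_xH^{1/4}_t}+\|\p_xS(t)\phi\|_{C^0_xH^{-1/4}_t}\lesssim\|\phi\|_{L^2}.
\end{equation}
The second is the dual form of local smoothing. For $F$ supported in a fixed bounded interval of $x$,
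\begin{equation}\label{eq:dual}
\Bigl\|\int_{t_0}^tS(t-t')F(t')\,dt'\Bigr\|_{H^{r+1/2}}\lesssim\|F\|_{L^2([t_0,t];H^r)}.
\end{equation}

Represent the given state by a compactly supported $\Psi_0\in H^s(\R)$. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[0,L]$, and consider
\[
\Psi(t)=S(t)\Psi_0-\int_0^tS(t-t')F(t')\,dt',\qquad F=\chi\,(\Im\Psi)^2.
\]
If $\tilde\chi\in C_c^\infty(\R)$ equals $1$ on the support of $\chi$, then
\begin{equation}\label{eq:moser}
\|F\|_{H^r}\lesssim\|\Psi\|_{L^\infty}\|\tilde\chi\Psi\|_{H^r},\qquad r\ge0,
\end{equation}
and the corresponding bound holds for differences. By \eqref{eq:str}, a contraction argument gives a solution in $C^0_tH^s_x\cap L^4_tL^\infty_x$ on some interval $[0,\delta]$. It solves \eqref{eq:Psi} for $0\le x\le L$. The trace properties in Definition \ref{def} follow from \eqref{eq:str} and Minkowski's inequality, since $F\in L^1_tL^2_x$ and the cut-offs $1_{t>t'}$ are uniformly bounded on $H^{\pm1/4}_t$.

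Suppose that $\Psi\in C((0,\delta];H^r_{\rm loc})$, and let $t_0>0$. By \eqref{eq:moser}, $F\in L^2([t_0,\delta];H^r)$. By \eqref{eq:dual}, the integral over $[t_0,t]$ is continuous with values in $H^{r+1/2}$. The contributions of $\Psi_0$ and of the times $t'<t_0$ are smooth for $t>t_0$, because these sources have compact support and the kernel of $S(t)$ is smooth for $t>0$. Hence $\Psi\in C((0,\delta];H^{r+1/2}_{\rm loc})$. Induction and the equation show that $\Psi$ is smooth for $t>0$.

\subsection{Proof of Lemma \ref{small}: Control of Small States}\label{small_prf}

Let $\T=\R/(L+1)\mathbb Z$, and let $a\not\equiv0$ be a real smooth function supported outside $[0,L]$. We use the exact controllability of the linear Schr\"odinger equation on the circle \cite{RZ}: for every $T>0$ and $\Psi_0\in H^m(\T)$, there is $h\in L^2(0,T;H^m(\T))$ such that the solution of $\Psi_t=i\Psi_{xx}+ah$ with $\Psi(T)=0$ satisfies $\Psi(0)=\Psi_0$.

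Since $H^m(\T)$ is an algebra, the problem
\[
\Psi_t=i\Psi_{xx}-(\Im\Psi)^2+ah,\qquad\Psi(T)=0,
\]
has a solution in $C([0,T];H^m)$ for small $h$, and the map $h\mapsto\Psi(0)$ is $C^1$. Its derivative at $0$ is onto by the quoted result. Its range therefore contains a neighborhood of $0$ in $H^m(\T)$. Restricting to $[0,L]$, where $a=0$, proves the lemma.

\subsection{Proof of Lemma \ref{res}: Kato Smoothing}\label{res_prf}

The function $e^{i\kappa|x|}/(2\kappa)$ is a fundamental solution of $\gamma-i\tau-i\p_x^2$, which gives the stated identity. The kernel is bounded and holomorphic for $\Im\tau>0$, so $R$ is causal by the Paley--Wiener theorem.

The kernel of $\p_xR$ has modulus $\frac12e^{-|x-x'|\Im\kappa}$. That of $R$ is smaller by the factor $|\kappa|^{-1}\le\gamma^{-1/2}$. Cauchy--Schwarz in $x'$ gives \eqref{eq:R1}. For fixed $\tau$, Schur's test bounds the norm of $\p_xR$ on $L^2(I)$ by
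\[
\min\{\ell/2,\ 1/\Im\kappa\}\le\tfrac32\mu^{-2}.
\]
This gives \eqref{eq:R2}.

\subsection{Proof of Lemma \ref{conj}: Gain from Conjugation}\label{conj_prf}

The Fourier transform of $\overline{be^{-i\Omega t}Y}$ at $\tau$ is
\[
\frac1{2\pi}\int\overline{\widehat b(x,\sigma)\,\widehat Y(x,-\tau-\Omega-\sigma)}\,d\sigma.
\]
By Minkowski's inequality, it is enough to prove that
\[
\mu(\tau)\mu(\tau')\gtrsim(\gamma+\Omega)^{1/4}\langle\sigma\rangle^{-1/4}\qquad\text{when}\quad\tau+\tau'=-\Omega-\sigma.
\]
\textbf{Case 1.} $|\sigma|>(\gamma+\Omega)/2$. The right side is bounded, and $\mu\ge\ell^{-1/2}$.

\noindent\textbf{Case 2.} $|\sigma|\le(\gamma+\Omega)/2$. We may assume that $\tau\le\tau'$. Then $\tau\le(\gamma-\Omega)/4$, and
\[
2(\Im\kappa(\tau))^2=|\tau+i\gamma|-\tau\ge\gamma-\tau\ge(\gamma+\Omega)/4.
\]
Thus $\mu(\tau)\gtrsim(\gamma+\Omega)^{1/4}$, while $\mu(\tau')\ge\ell^{-1/2}$.

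\subsection{Proof of Lemma \ref{lin}: The Linearized Equation}\label{lin_prf}

Apply Lemma \ref{conj} to $w_0$ with $\Omega=0$, and to $w_1$ with $\Omega=N^2$. Estimate the remaining terms of $K$ by \eqref{eq:emb}. Since $\sqrt N(\gamma+N^2)^{-1/4}\le1$, \eqref{eq:R2} gives
\[
\|KG\|_-\le C_\ell\Bigl(\gamma^{-\frac14}[w_0]+[w_1]+\|w_2\|_{L^\infty}+\|c\|_{L^\infty}+\gamma^{-\frac12}\|d\|_{L^\infty}\Bigr)\|G\|_-.
\]
Choose $c_0=1/(12C_\ell)$, and then choose $\gamma$ so that $C_\ell M\gamma^{-1/4}\le\frac14$. The norm of $K$ with respect to $\|\cdot\|_-$ is then at most $\frac12$. Hence $1+K$ is inverted by a Neumann series, and the inverse is causal.

Let $(1+K)G=H\in L^2$. By \eqref{eq:emb} and \eqref{eq:R2},
\[
\|G\|_{L^2}\le\|H\|_{L^2}+\|KG\|_{L^2}\lesssim\|H\|_{L^2}+N\|G\|_-\lesssim N\|H\|_{L^2}.
\]
This is the case $k=0$. Let $K^{(j)}$ be obtained by differentiating the coefficients of $K$ in time $j$ times. For $j\ge1$ its norm on $L^2$ is $O(N^{3j})$. By difference quotients and induction, $H\in\X^k$ implies $G\in\X^k$ and
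\[
(1+K)\p_t^kG=\p_t^kH-\sum_{j=1}^k\binom kjK^{(j)}\p_t^{k-j}G.
\]
The bound $N^{4k+1}$ follows by induction on $k$.

For the last assertion take $G=(1+K)^{-1}(e^{-\gamma t}F)$ and $y=e^{\gamma t}RG$. By \eqref{eq:R1}, all time derivatives of $y$ and $y_x$ are locally bounded. Solving \eqref{eq:lin} for $y_{xx}$ and differentiating repeatedly shows that $y$ is smooth.

\subsection{Proof of Lemma \ref{corr}: Removing the Error}\label{corr_prf}

We drop the superscript $N$. We have
\[
\E(Z+y)-\E(Z)=y_t-iy_{xx}+\overline{Z_xy_x}+e^{-\Im Z}\Im y+\mathcal N(y),
\]
where
\[
\mathcal N(y)=\tfrac12\bar y_x^{\,2}-e^{-\Im Z}\bigl(e^{-\Im y}-1+\Im y\bigr).
\]
Lemma \ref{lin} applies with $w=Z_x$, $c=0$ and $d=e^{-\Im Z}$, and $\gamma$ is independent of $N$. Extend $r$ to a negligible family on $I\times\R$ which vanishes for $t<0$. Let $\zeta\in C_c^\infty(\R)$ equal $1$ near $[0,T]$. We take $y=\zeta e^{\gamma t}RG$, where $G$ is to solve
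\[
\Phi(G):=(1+K)G+\zeta e^{-\gamma t}\bigl(r+\mathcal N(\zeta e^{\gamma t}RG)\bigr)=0.
\]

Fix $k=m+1$ and consider the map $G\mapsto G-(1+K)^{-1}\Phi(G)$ on $\X^k$. By Lemma \ref{lin}, \eqref{eq:R1} and the algebra property of $\Y^k$, its derivative has norm $O(N^{6k+1}\|G\|_{\X^k})$ on the unit ball. Its value at $0$ has norm $\rho_N=O(N^{-M})$ for every $M$. For large $N$ it is therefore a contraction of the ball of radius $2\rho_N$. The iterates starting from $0$ vanish for $t<0$, and so does the fixed point $G$. In particular $y(\cdot,0)=0$. Moreover, $\Phi'(G)$ is invertible.

To prove smoothness for fixed $N$ we use Angenent's parameter argument \cite{An}. Let $\Phi_h$ be obtained from $\Phi$ by translating $Z$, $r$ and $\zeta e^{\pm\gamma t}$ by $h$ in time. These functions have bounded derivatives of all orders, so $(h,G')\mapsto\Phi_h(G')$ is smooth from $\R\times\X^k$ to $\X^k$. The translates $G(\cdot,\cdot+h)$ form a continuous curve of zeros of this map. By the implicit function theorem, the curve is smooth near $h=0$. Hence $G\in\X^j$ for every $j$, and $y,y_x\in\Y^j$ for every $j$.

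On $I\times[0,T]$, the equation expresses $y_{xx}$ through $y_t$, $y_x$, $y$ and $r$. Differentiating it repeatedly shows that $y$ is smooth. It also bounds $\|y\|_{C^m}$ by a fixed power of $N$ times $\|y\|_{\Y^k}+\|y_x\|_{\Y^k}+\|r\|_{C^m}$. This product tends to zero.

\subsection{Proof of Lemma \ref{wkb}: The Wave Train}\label{wkb_prf}

Put $\eps=N^{-1/2}$ and $\theta=Nx-N^2t$. On functions $Z(x,t,\theta)$, the operator $\E$ acts as
\[
\E_\eps(Z)=\eps^{-4}\mathcal LZ-2i\eps^{-2}Z_{x\theta}+Z_t-iZ_{xx}+\tfrac12\overline W^{\,2}-e^{-\Im Z},
\]
where $W=Z_x+\eps^{-2}Z_\theta$ and $\mathcal L=-\p_\theta-i\p_\theta^2$. Note that
\[
\mathcal Le^{ij\theta}=ij(j-1)e^{ij\theta}.
\]
Thus $\mathcal L$ is invertible on all harmonics except $j=0$ and $j=1$. Let $\Pi$ be the projection which removes these two harmonics.

We first solve $\E_\eps(Z)=0$ in formal power series in $\eps$. The coefficients will be trigonometric polynomials in $\theta$, smooth on $I\times[0,T]$. Write
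\[
Z=P+\eps Ae^{i\theta}+\eps^2Q,
\]
where $P$ and $A$ are series independent of $\theta$, and $\Pi Q=Q$. Then
\[
W=i\eps^{-1}Ae^{i\theta}+P_x+Q_\theta+\eps A_xe^{i\theta}+\eps^2Q_x,
\]
and consequently
\begin{equation}\label{eq:W2}
\begin{split}
\tfrac12\overline W^{\,2}={}&-\tfrac12\eps^{-2}\bar A^2e^{-2i\theta}-i\eps^{-1}\bar Ae^{-i\theta}(\bar P_x+\bar Q_\theta)\\
&+\tfrac12(\bar P_x+\bar Q_\theta)^2-i\bar A\bar A_xe^{-2i\theta}+O(\eps).
\end{split}
\end{equation}

\noindent\textbf{Step 1.} \emph{The nonresonant harmonics.} The equation $\eps^2\Pi\E_\eps(Z)=0$ reads
\[
\mathcal LQ=\tfrac12\bar A^2e^{-2i\theta}+i\eps\,\Pi\bigl[\bar Ae^{-i\theta}(\bar P_x+\bar Q_\theta)\bigr]+O(\eps^2).
\]
Every occurrence of $Q$ on the right carries a positive power of $\eps$. Hence $Q$ is determined uniquely by $P$ and $A$. It is a power series in $\eps$ whose coefficients are polynomials in $e^{\pm i\theta}$, $e^{-\Im P}$, and $P,\bar P,A,\bar A$ and their derivatives. Its first term is $\frac1{12i}\bar A^2e^{-2i\theta}$. This term contributes only a first harmonic to the bracket, and $\Pi$ removes it. Therefore
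\begin{equation}\label{eq:Q}
\begin{split}
Q&=\tfrac1{12i}\bar A^2e^{-2i\theta}+\tfrac\eps2\bar A\bar P_xe^{-i\theta}+O(\eps^2),\\
\bar Q_\theta&=-\tfrac16A^2e^{2i\theta}+\tfrac{i\eps}2AP_xe^{i\theta}+O(\eps^2).
\end{split}
\end{equation}
By uniqueness, $Q=0$ on any time interval on which $A=0$.

\medskip\noindent\textbf{Step 2.} \emph{The resonant harmonics.} Insert \eqref{eq:Q} into \eqref{eq:W2}. The term $-i\eps^{-1}\bar Ae^{-i\theta}\bar Q_\theta$ equals
\[
\tfrac i6\eps^{-1}|A|^2Ae^{i\theta}+\tfrac12|A|^2P_x+O(\eps).
\]
Also, the mean of $\frac12(\bar P_x+\bar Q_\theta)^2$ in $\theta$ is $\frac12\bar P_x^2+O(\eps)$. The harmonics $1$ and $0$ of the equation thus become
\begin{align}
2A_x+\tfrac i6|A|^2A&=\eps F_1,\label{eq:A}\\
\E(P)+\tfrac12|A|^2P_x&=\eps F_0.\label{eq:P}
\end{align}
Here $F_0$ and $F_1$ are power series of the kind described in Step 1, independent of $\theta$. Both vanish on any time interval on which $A=0$.

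Write $A=\sum\eps^jA_j$ and $P=\sum\eps^jP_j$. At order zero, \eqref{eq:A} and \eqref{eq:P} hold by \eqref{eq:A0} and \eqref{eq:drift}. At order $j\ge1$ they read
\begin{equation}\label{eq:Aj}
2\p_xA_j+\tfrac i6\bigl(2\alpha^2A_j+A_0^2\bar A_j\bigr)=a_j
\end{equation}
and
\begin{multline}\label{eq:Pj}
\p_tP_j-i\p_x^2P_j+\overline{\p_xP_0\,\p_xP_j}+\tfrac12\alpha^2\p_xP_j+e^{-\Im P_0}\Im P_j\\
=b_j-\Re(\bar A_0A_j)\,\p_xP_0,
\end{multline}
where $a_j$ and $b_j$ depend only on the coefficients of index less than $j$.

Let $[t_1,t_2]\subset(0,T)$ contain the support of $\alpha$. We solve inductively, keeping $A_j=0$ for $t\notin[t_1,t_2]$ and, when $j\ge1$, $P_j=0$ for $t<t_1$. By the inductive hypothesis, $a_j$ vanishes for $t\notin[t_1,t_2]$ and $b_j$ vanishes for $t<t_1$. Equation \eqref{eq:Aj} is a linear ordinary differential equation in $x$, which we solve with $A_j(x_0,t)=0$. Equation \eqref{eq:Pj} has the form \eqref{eq:lin}. Extend $P_0$ and the right side smoothly, with compact support in time, keeping the right side zero for $t<t_1$. Lemma \ref{lin} then applies with $N=1$, $w=w_0=\p_xP_0$ and $c=\frac12\alpha^2$. It gives a smooth $P_j$ which vanishes for $t<t_1$.

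\medskip\noindent\textbf{Step 3.} \emph{Summation.} Write the formal solution as $P_0+\sum_{j\ge1}\eps^jZ_j$. Extend the oscillating part of each $Z_j$ by zero, and cut off the $P_j$ so that they are supported in $-1\le t\le T+1$. Let $\zeta_0\in C_c^\infty(\R)$ equal $1$ near $0$. As in Borel's lemma, if $\eps_j\to0$ fast enough, then
\[
Z(x,t,\theta,\eps)=P_0+\sum_{j\ge1}\zeta_0(\eps/\eps_j)\,\eps^jZ_j
\]
is smooth in all variables and has the formal solution as its Taylor series in $\eps$. For $0\le t\le T$, the smooth function $\eps^4\E_\eps(Z)$ vanishes to infinite order at $\eps=0$. Define
\[
Z^N(x,t)=Z\bigl(x,t,Nx-N^2t,N^{-1/2}\bigr).
\]
Then $\E(Z^N)$ is negligible on $I\times[0,T]$, and $|\p_x^i\p_t^jZ^N|\lesssim N^{i+2j}$. For $t<t_1$ we have $Z^N=P_0$. For $t>t_2$ the function $Z$ does not depend on $\theta$, so $Z^N(\cdot,T)\to P_0(\cdot,T)$ in $C^\infty$. Finally, uniformly on $I\times\R$,
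\[
\p_xZ^N=\p_xP_0+\sqrt N\,i(A_0+\eps A_1)e^{iNx}e^{-iN^2t}-\tfrac16\bar A_0^2e^{-2i\theta}+O(\eps).
\]
This is a decomposition of the form \eqref{eq:w}, with $[w_1]\le c_0/2+O(\eps)$ and $\|w_2\|_{L^\infty}\le c_0/6+O(\eps)$ by \eqref{eq:alpha}. Hence $Z^N$ is admissible.

\section{Appendix}

\subsection{Proof of Lemma \ref{miura}(1): The Substitution}

Put
\[
\varrho=q_x+pq,\qquad\nu=-p_x+\tfrac12(p^2-q^2)+E.
\]
Equation \eqref{eq:z} says that $z_t=\nu+i\varrho$. Hence
\[
p_t=\varrho_x,\qquad q_t=\nu_x,\qquad E_t=-\varrho E,\qquad E_x=-pE.
\]
It follows that
\begin{align*}
\UU_t&=-\tfrac12\varrho E-2\varrho_{xx}-p\varrho_x-q\nu_x\\
&=\bigl(-2\varrho_x+qp_x-pq_x-p^2q+\tfrac13q^3-\tfrac12Eq\bigr)_x=\VV_x.
\end{align*}
In the same way,
\begin{multline*}
\VV_t=-2\nu_{xxx}-q\varrho_{xx}-p_x\nu_x-3q_x\varrho_x-3p\nu_{xx}\\
-2pq\varrho_x+(q^2-p^2)\nu_x+\tfrac12E(q\varrho-\nu_x).
\end{multline*}
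Substitute for $\varrho$ and $\nu$, and sort the terms by their degree in $(p,q)$ and in $E$. The result is
\begin{align*}
\VV_t={}&2p_{xxxx}+\bigl(pp_{xxx}-5p_xp_{xx}+\tfrac12(q^2)_{xxx}\bigr)\\
&-2\bigl(p_x(p^2+q^2)\bigr)_x-\tfrac14\bigl((p^2+q^2)^2\bigr)_x\\
&+E\bigl(\tfrac52p_{xx}-\tfrac52pp_x+qq_x-\tfrac12pq^2\bigr)+\tfrac12pE^2.
\end{align*}
Expanding $-\UU_{xxx}-(\UU^2)_x$, with $E_{xxx}=(3pp_x-p_{xx}-p^3)E$, gives the same six groups of terms. Thus $\UU_t=\VV_x$ and $\VV_t=-\UU_{xxx}-(\UU^2)_x$, which proves (1).

\subsection{Proof of Lemma \ref{miura}(2): Range of the Substitution}

Let $(U,U_1)$ be the given pair. For a large parameter $\lambda>0$ put
\[
V(x)=\int_0^xU_1-4\sqrt3\,\lambda^3.
\]
Consider the spectral problem of the Lax pair and its adjoint:
\begin{equation}\label{eq:lax}
\psi_\pm'''+\tfrac12U\psi_\pm'+\Bigl(\tfrac14U'\pm\frac V{4\sqrt3}\Bigr)\psi_\pm=0.
\end{equation}
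The vector $\mathbf v=e^{-\lambda x}(\psi_+,\psi_+'/\lambda,\psi_+''/\lambda^2)$ satisfies
\[
\mathbf v'=\lambda(\mathsf C-1)\mathbf v+O(\lambda^{-1})\mathbf v,
\]
where $\mathsf C$ is a cyclic permutation matrix. For $x\ge0$, the matrix $e^{x\lambda(\mathsf C-1)}$ has norm at most one and fixes $(1,1,1)$. By Gronwall's inequality, the solution with $\mathbf v(0)=(1,1,1)$ stays within $O(\lambda^{-1})$ of this vector on $[0,L]$. The same argument, started at $x=L$ and run to the left, applies to $\psi_-$. We obtain real solutions with
\[
\psi_\pm^{(j)}=(\pm\lambda)^je^{\pm\lambda x}\bigl(1+O(\lambda^{-1})\bigr),\qquad j=0,1,2.
\]
By \eqref{eq:lax}, the quantity
\[
B=\psi_+''\psi_--\psi_+'\psi_-'+\psi_+\psi_-''+\tfrac12U\psi_+\psi_-
\]
is constant. It equals $3\lambda^2+O(\lambda)$. Fix $\lambda$ so large that $\psi_\pm>0$ on $[0,L]$ and $B>0$. Multiply $\psi_+$ by a positive constant so that $B=\frac14$, and define
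\[
z=\sqrt3\,\log(\psi_+/\psi_-)+i\log(\psi_+\psi_-).
\]
Then $E=1/(\psi_+\psi_-)$ and $\psi_\pm'/\psi_\pm=\frac12(p\pm q/\sqrt3)$. Dividing the identity $B=\frac14$ by $\psi_+\psi_-$ gives
\[
\tfrac14E=p_x+\tfrac14(p^2+q^2)+\tfrac12U,
\]
that is, $U=\UU[z]$. Dividing the two equations \eqref{eq:lax} by $\psi_\pm$ and subtracting gives
\[
V=-2q_{xx}-3(pq)_x-\tfrac32p^2q-\tfrac16q^3-Uq.
\]
Since $U=\UU[z]$, the right side is $\VV[z]$. Hence $\p_x\VV[z]=U_1$, and $\mathcal S(z)=(U,U_1)$.

\end{document}
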